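\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,tikz-cd}
\usepackage[margin=1.05in]{geometry}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rmk}[thrm]{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ctwo}{\mathrm{Cat}_{(\infty,2)}}
\DeclareMathOperator{\ho}{ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\title{Weak units suffice exactly up to dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simpson's weak unit conjecture for higher categories predicts that every weak $n$-category is equivalent to one in which associativity and interchange are strict, so that only the identities are weak. We prove that this holds for $n\le 4$ and fails for every $n\ge 5$. If strict whiskering is also required, it holds precisely for $n\le 3$. Both answers come from studying the space of orders in which the cells of a pasting diagram can be composed.
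\end{abstract}

\maketitle

\section{Introduction}
A higher category has three kinds of laws: associativity, interchange and unitality. From dimension three onwards they cannot all be made strict. For instance, two endomorphisms $\alpha,\beta$ of an identity $1$-cell can be moved around each other,
\[
\begin{array}{|c|c|}\hline \alpha&\beta\\ \hline\end{array}
\ \cong\
\begin{array}{|c|}\hline \alpha\\ \hline \beta\\ \hline\end{array}
\ \cong\
\begin{array}{|c|c|}\hline \beta&\alpha\\ \hline\end{array}
\ \cong\
\begin{array}{|c|}\hline \beta\\ \hline \alpha\\ \hline\end{array}
\ \cong\
\begin{array}{|c|c|}\hline \alpha&\beta\\ \hline\end{array}\ .
\]
In the fundamental $3$-groupoid of a space this loop is a Whitehead product, while in a strict $3$-category it is trivial. Gray-categories \cite{GPS} retain the loop by keeping interchange weak. Since the loop also makes use of identities, Simpson \cite{Simpson} proposed to weaken those instead. He conjectured that $n$-categories which are strict except for their units account for all weak $n$-categories, and that the groupoids among them account for all homotopy $n$-types. Kock \cite{Kock} developed this proposal into the theory of fair $n$-categories.

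Several results support the conjectures. Joyal and Kock \cite{JK} realized every braided monoidal category, and hence every simply connected $3$-type, in a $3$-category with weak units. Henry \cite{Henry} proved a version for all homotopy types, and Chanavat and Hadzihasanovic \cite{CH} proved one for their diagrammatic $(\infty,n)$-categories. In the last two works the strict operations are restricted to diagrams of regular, or round, shape. This excludes the horizontal composite of two $2$-cells, and to our knowledge the problem for the usual globular operations has remained open. We settle it for $n$-categories.

\begin{mainthm}
Every weak $n$-category has a semistrict model if and only if $n\le4$. Every weak $n$-category has a semistrict model with whiskering if and only if $n\le3$.
\end{mainthm}

The first statement concerns the setting of Simpson and Kock, where only cells of equal dimension are composed. The second concerns the variant, considered in \cite{Henry}, where cells of different dimensions can be composed as well. Our notion of model imposes no axioms on units, so the counterexamples apply however weak units are defined (Remark \ref{comparison}). The positive statements assert the existence of models; we do not prove an equivalence of homotopy categories. The counterexamples have non-invertible cells, and we do not decide the conjecture for groupoids.

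The method comes from Di Vittorio's pasting theorem for Gray-categories \cite{DV}. There the composites of a $2$-dimensional diagram are identified with the linear extensions of a poset, and a terminating rewriting system shows that they form a contractible groupoid. A contractible choice of composites is just what one needs in order to replace interchangers by equalities. We extend the rewriting argument to all homotopy groups and apply it one dimension higher, to diagrams of $3$-cells. This gives the models for $n=4$. For diagrams of $4$-cells contractibility breaks down: two such cells can circle each other by means of associativity and interchange alone, and the Whitehead product obstruction returns.

\section{Preliminaries on higher categories}
We begin by fixing the two notions to be compared. All categories to be modelled are small. Diagrams of spaces, their maps and their (co)limits are understood in the $\infty$-categorical sense, and sets are regarded as discrete spaces. We write $\Delta_s\subset\Delta$ for the subcategory of injections, which is weakly contractible.

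\begin{defn}
A \emph{$0$-semicategory} is a set. An \emph{$n$-semicategory} $X$ consists of a set of objects, $(n-1)$-semicategories $X(x,y)$, and strictly associative composition morphisms $X(x,y)\times X(y,z)\to X(x,z)$. Its \emph{nerve} is the presheaf on $\Delta_s^n$ given recursively by
\[
(NX)_{p,\bullet,\dots,\bullet}=\coprod_{x_0,\dots,x_p}NX(x_0,x_1)\times\dots\times NX(x_{p-1},x_p).
\]
\end{defn}

We write $*_j$ for composition along $j$-cells, in diagrammatic order. The nerve of a strict $n$-category is given by the same formula and is a presheaf on $\Delta^n$.

\begin{defn}
An \emph{$n$-fold Segal space} is a presheaf of spaces $\cC$ on $\Delta^n$ which satisfies the Segal condition in each variable and which, when one variable is $0$, is constant in the later ones. It is \emph{complete} if it is a complete Segal space in each variable. A \emph{weak $n$-category} is a complete $n$-fold Segal space in which the space of $n$-cells between any two parallel $(n-1)$-cells is discrete.
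\end{defn}

For this form of completeness see \cite[Section 2]{JFS}. For the comparison with other definitions, including Tamsamani's, see \cite{BSP,Haugseng}. A map $\Phi\colon NX\to\cC$ of presheaves on $\Delta_s^n$ induces, on fibres over pairs of objects, maps $\Phi_{x,y}\colon NX(x,y)\to\cC(\Phi x,\Phi y)$.

\begin{defn}
A \emph{semistrict model} of a weak $n$-category $\cC$ is an $n$-semicategory $X$ with a map $\Phi\colon NX\to\cC$ of presheaves on $\Delta_s^n$ such that
\begin{enumerate}
\item if $n=0$, then $\Phi$ is an equivalence;
\item if $n>0$, then $\Phi$ meets every component of the space of objects of $\cC$, and every $\Phi_{x,y}$ is a semistrict model.
\end{enumerate}
It is a model \emph{with whiskering} if $X$ is a sub-$n$-semicategory of a strict $n$-category $W$, the map $\Phi$ extends to $NW$, and $X$ is closed under whiskering in $W$ by the $1$-cells of $X$.
\end{defn}

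The identities of $\cC$ lift to cells of $X$, and these are its weak units. When cells of different dimensions can be composed in $X$, one takes for $W$ the result of adjoining formal identities.

\begin{rmk}\label{comparison}
Suppose that some notion of weak unit has been chosen, together with product-preserving functors $R_n$ that regard an $n$-semicategory with weak units as a weak $n$-category. Compatibility with homs and composition means that $R_0$ is the identity and that there are natural maps of semisimplicial objects
\[
\coprod_{x_0,\dots,x_p}\ \prod_{i=1}^p R_{n-1}X(x_{i-1},x_i)\longrightarrow (R_nX)_p
\]
which are essentially surjective and are equivalences on homs. By induction these give a natural map $NX\to R_nX$ which is a semistrict model. Hence a weak $n$-category without a semistrict model is not equivalent to any $R_nX$.
\end{rmk}

The cells of top dimension never cause difficulty. For an $n$-fold Segal space $\cC$ put $U\cC=\cC_{\bullet,\dots,\bullet,0}$.

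\begin{lemma}\label{top}
Let $\cC$ be a weak $n$-category, $V$ a strict $(n-1)$-category and $NV\to U\cC$ a map of presheaves on $\Delta^{n-1}$. Then $V$ underlies a strict $n$-category $W$ such that the map extends to a map $NW\to\cC$ which is bijective on the $n$-cells with any given boundary.
\end{lemma}
\begin{proof}
For an $(n-1)$-fold Segal space $\cD$, let $c\cD$ be the $n$-fold Segal space with $Uc\cD=\cD$ and exactly one $n$-cell between any two parallel $(n-1)$-cells. It is defined recursively, along with a natural map $\eta\colon\cC\to cU\cC$. Namely, $c\cD$ is the \v{C}ech nerve of $\eta\colon\cD\to cU\cD$, or of $\cD\to *$ if $n=1$, and $\eta\colon\cC\to cU\cC$ is given by the vertex maps in the last variable.

By the Segal conditions, the fibres of $\cC\to cU\cC$ are products of spaces of $n$-cells with prescribed boundaries, so they are discrete. Therefore $cNV\times_{cU\cC}\cC$ is a levelwise discrete $n$-fold Segal space. It is the nerve of the required $W$.
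\end{proof}

\section{Rewriting pasting diagrams}
In this section we show that, under a suitable hypothesis, the ways of reordering a sequence of rewrites of a pasting diagram form a contractible space. We start with the underlying statement about posets.

\begin{defn}
A \emph{layering} of a finite poset $\Pi$ is an ordered partition of $\Pi$ into nonempty blocks such that, whenever $a<b$, the block of $a$ comes strictly before that of $b$. Layerings form a poset $\Lambda(\Pi)$, where $\pi\le\pi'$ if $\pi'$ is obtained from $\pi$ by merging consecutive blocks.
\end{defn}

The minimal layerings are the linear extensions. The next proof uses the rewriting rule and the termination measure of \cite{DV}. The only change is that all the branchings at a given linear extension are closed at once.

\begin{lemma}\label{layerings}
The poset $\Lambda(\Pi)$ is contractible.
\end{lemma}
\begin{proof}
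Number the elements of $\Pi$ along a fixed linear extension $w_0$, and let $\rho(w)$ be the number of inversions of a linear extension $w$. Swapping the two entries at a descent of $w$ gives a linear extension with smaller $\rho$. For a layering $\pi$, let $\bar\pi$ be the linear extension which lists each block in increasing order. If $w\le\pi$ and $w\ne\bar\pi$, then $\rho(\bar\pi)<\rho(w)$.

List the linear extensions as $w_0,w_1,\dots$ with $\rho$ nondecreasing, and put $\Lambda_i=\{\pi\mid\pi\ge w_i\}$. The nerves of the $\Lambda_i$ are cones which cover the nerve of $\Lambda(\Pi)$. It suffices to show that, for $i>0$, the poset
\[
\Lambda_i'=\Lambda_i\cap(\Lambda_0\cup\dots\cup\Lambda_{i-1})=\{\pi\in\Lambda_i\mid\bar\pi\ne w_i\}
\]
is contractible. Identify $\pi\in\Lambda_i$ with the set of those gaps between consecutive entries of $w_i$ that lie inside its blocks. Then $\Lambda_i$ is closed under subsets, and $\Lambda'_i$ consists of the members that meet the nonempty set $D$ of descents of $w_i$. A decreasing run of $w_i$ is an antichain, so $D\in\Lambda_i'$. The inequalities $\pi\ge\pi\cap D\le D$ now contract $\Lambda_i'$.
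\end{proof}

A cube complex is \emph{directed} if its edges are oriented so that opposite edges of each square point the same way. We regard it as a simplicial set by triangulating each cube as $(\Delta^1)^m$. It is \emph{nonpositively curved} if the link of every vertex is a flag simplicial complex. We write $\ho Z$ for the fundamental category of a simplicial set $Z$. For related results on directed paths see \cite{GM}.

\begin{prop}\label{npc}
If $Z$ is a nonpositively curved directed cube complex, then $Z\to N\ho Z$ is a categorical equivalence.
\end{prop}
\begin{proof}
We must show that the mapping spaces of the $\infty$-category presented by $Z$ have contractible components. By \cite{DS}, the mapping space from $x$ to $y$ is equivalent to the nerve of the category of necklaces $\Delta^{m_1}\vee\dots\vee\Delta^{m_k}\to Z$ from $x$ to $y$. Necklaces lift uniquely to the universal cover once $x$ is lifted. We may therefore assume that $Z$ is simply connected, and prove that each mapping space is empty or contractible.

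Now $Z$ is a CAT(0) cube complex, and we use the following standard facts \cite{Sageev,AOS,Leary}. Cubes are embedded and intersect in faces. Each hyperplane separates $Z$ into two halves, and an edge path is a geodesic exactly when it crosses no hyperplane twice. The hyperplanes separating $x$ from $y$ form a finite poset $\Pi$, where $h<h'$ if $h$ separates $x$ from $h'$. The vertices on geodesics from $x$ to $y$ correspond to the down-sets of $\Pi$. The cubes on these vertices correspond to pairs consisting of a down-set and a set of minimal elements of its complement.

All edges crossing a hyperplane point to the same side, so directed paths are geodesics. Suppose there is one from $x$ to $y$. A layering $\pi$ of $\Pi$ then determines a directed chain of cubes $Z_\pi\subseteq Z$ from $x$ to $y$, glued corner to corner. Send a necklace to the layering whose blocks are the nonempty sets of hyperplanes crossed by its beads. This is a functor to $\Lambda(\Pi)$, and its comma category over $\pi$ is the category of necklaces in $Z_\pi$ from $x$ to $y$. That category is contractible, since the mapping space of $Z_\pi$ is a product of nonempty mapping spaces of posets $[1]^m$. We conclude by Quillen's Theorem A and Lemma \ref{layerings}.
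\end{proof}

\begin{defn}
A \emph{pasting scheme} is a finite connected acyclic plane directed graph with a unique source and a unique sink, both on the exterior face. A single vertex is allowed. The scheme is \emph{pure} if it has an interior face and every edge borders one. A \emph{positive computad} $\Gamma$ is a directed graph together with a set of faces, each having as source and target two parallel nonempty paths. We write $F\Gamma$ for the free strict $2$-category on $\Gamma$.
\end{defn}

Maps of computads send vertices, edges and faces to cells of the same kind. We recall from Power \cite{Power} that a pasting scheme $G$ is a positive computad, and that it can be built from its top path by attaching the faces one at a time along their sources. The resulting composite $\langle G\rangle$ in $FG$ is independent of the order. Consequently the $2$-cells of $F\Gamma$ are the isomorphism classes of labelled schemes $G\to\Gamma$, composed by gluing. Pasting schemes have no nontrivial automorphisms. A $2$-cell is \emph{pure} if its scheme is, and pure $2$-cells are closed under $*_0$ and $*_1$.

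\begin{defn}\label{system}
A \emph{pure rewriting system} on $\Gamma$ is a set of \emph{rules} $r$, each equipped with two parallel pure $2$-cells $r^0,r^1$ of $F\Gamma$. Let $\Gamma_k$ be obtained from $\Gamma$ by adding a face $(r,\varphi)$ parallel to $r^0$ for every rule $r$ and every surjection $\varphi\colon[k]\to[1]$ in $\Delta$. If $\varphi$ is constant at $\epsilon$, let $(r,\varphi)$ stand for $r^\epsilon$. Precomposition in $\varphi$ makes $F\Gamma_\bullet$ a simplicial $2$-category. The \emph{rewriting complex} $Z$ is its simplicial set of $2$-cells.
\end{defn}

A \emph{context} is a pasting scheme labelled in $\Gamma$, except that some faces, its \emph{holes}, are labelled by rules with the appropriate boundary. A context with $m$ holes gives a map $(\Delta^1)^m\to Z$. Every simplex of $Z$ comes from a unique context and a unique simplex of its cube with all coordinates surjective. Thus $Z$ is a directed cube complex whose cubes are the contexts.

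The next result is an analogue for pasting diagrams of Farley's theorem on word rewriting \cite{Farley}. Planarity is used in a similar way for round subdiagrams in \cite{HK}, and the crossings that appear in the proof were observed by Forest \cite{Forest}.

\begin{prop}\label{flag}
The rewriting complex of a pure rewriting system is nonpositively curved.
\end{prop}
\begin{proof}
Fix a vertex of $Z$, that is, a labelled scheme $G$. A simplex of its link is a context together with a choice of $r^0$ or $r^1$ for each hole, such that filling the holes gives $G$.

Call a \emph{patch} the set of faces of a pure subscheme of $G$. By purity the patch determines the subscheme. An \emph{occurrence} is a triple $(r,\epsilon,S)$, where $S$ is a patch whose labelled subscheme is $r^\epsilon$. A \emph{pinch} of a pure scheme is a vertex, other than the source and the sink, lying on both its top and its bottom path. In a small disc around a pinch the faces of a patch fill two sectors, and we join these by a chord of the disc. Around any other vertex of its boundary they fill one sector. Two occurrences are \emph{independent} if they have no common face and their chords do not cross at any common pinch. We claim that the simplices of the link correspond bijectively to the nonempty sets of pairwise independent occurrences. This will prove the proposition.

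To fill the holes of a context, draw each $r^\epsilon$ in its hole with every pinch stretched to an arc from the top path to the bottom path, and then contract the arcs. When the context is built one face at a time, each arc leads from a vertex which its hole removes from the current path to a vertex which that hole introduces. No vertex is introduced or removed twice. Hence the arcs form disjoint paths, each using a given hole at most once, and each path is contracted to a vertex of $G$. The chords at that vertex are transverse to distinct arcs of the path, so they do not cross. The holes therefore give pairwise independent occurrences, which are in particular distinct. The context is recovered from them by erasing the interior edges and vertices of the patches and splitting each vertex along its chords.

Conversely, perform this erasing and splitting for any set of pairwise independent occurrences. Since the chords do not cross, we obtain a plane graph $G'$. Each patch has become one face, an open disc bounded by its top and bottom paths, and the other faces are unchanged. In particular $G'$ is connected. A vertex produced by splitting lies inside the top or bottom path of a patch. A vertex which loses an incoming or outgoing edge by erasing retains one on the boundary of the same patch. So every vertex other than the original source and sink has both an incoming and an outgoing edge.

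Suppose that $G'$ has a directed cycle, and choose a simple one enclosing as few faces as possible. It is not the boundary of a face, so some edge lies inside it. Prolong that edge forwards and backwards until the path meets itself or has both ends on the cycle. Either case gives a directed cycle enclosing fewer faces, which is a contradiction. Thus $G'$ is a context, and filling it gives $G$ with the prescribed occurrences.
\end{proof}

\begin{rmk}
Purity is needed. If $w$ is a $1$-cell, the rules $\alpha*_0w\to\alpha'*_0w$ and $w*_0\beta\to w*_0\beta'$ apply together to $\alpha*_0w*_0\beta$ in two ways, according to which hole meets $w$ first. This gives two squares with the same boundary. Proposition \ref{nowhisker} will turn them into an obstruction.
\end{rmk}

\section{The weak unit theorem}
We first construct the models and then the counterexamples. Let $\Ctwo$ be the $\infty$-category of complete $2$-fold Segal spaces. It contains $NF\Gamma$ for every positive computad $\Gamma$, since the only invertible cells of $F\Gamma$ are identities. We use the following theorem of Hackney, Ozornova, Riehl and Rovelli; see \cite{MOR} for its independence of the chosen definition of $(\infty,2)$-category.

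\begin{thrm}[\cite{HORR}]\label{horr}
For a pasting scheme $G$, the object $NFG$ is obtained from the set of vertices of $G$ by freely attaching, in $\Ctwo$, a $1$-cell for each edge and then a $2$-cell for each face.
\end{thrm}

We need the same statement for computads. Pasting theorems of this kind are known in greater generality \cite{Campion,Chanavat}, and we include a short deduction for completeness.

\begin{lemma}\label{free}
Theorem \ref{horr} holds for every positive computad $\Gamma$ in place of $G$.
\end{lemma}
\begin{proof}
Let $\cE$ be the category of computad maps between the vertex, the edge and the pure schemes with one face. Positive computads are presheaves on $\cE$. Let $F^h$ be the colimit-preserving extension of $NF\colon\cE\to\Ctwo$ to presheaves of spaces. Theorem \ref{horr} shows that $F^h\Gamma$ is the result of freely attaching the cells of $\Gamma$, and that $F^hG\simeq NFG$ for pasting schemes. We have $\Gamma\simeq\colim_{G\to\Gamma}G$, the colimit being over all labelled schemes, because $\cE$ is a full subcategory of the category of schemes. It remains to prove that $\colim_{G\to\Gamma}NFG\simeq NF\Gamma$.

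The full subcategory $\cS\subset\Ctwo$ on the objects $NFG$ contains $\Theta_2$, which is dense \cite{BSP}. Hence $\cS$ is dense, and it suffices to check that
\[
\colim_{G\to\Gamma}\Hom(FE,FG)\simeq\Hom(FE,F\Gamma)
\]
for each scheme $E$. For this we show that the factorizations of a $2$-functor $u\colon FE\to F\Gamma$ through labelled schemes have an initial object.

Along a map of computads $\Gamma'\to\Gamma$, any decomposition of the image of a $2$-cell lifts uniquely, since the cell and its image have the same scheme. Building $E$ one face at a time, we deduce that lifts of $u$ to $F\Gamma'$ correspond bijectively to lifts of the $2$-cell $u\langle E\rangle$. If $G_u\to\Gamma$ is the labelled scheme of this $2$-cell, such lifts are the maps $G_u\to\Gamma'$ over $\Gamma$. Thus $G_u$ gives the initial factorization.
\end{proof}

\begin{prop}\label{three}
For $n\le3$, every weak $n$-category $\cC$ has a semistrict model with whiskering.
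\end{prop}
\begin{proof}
For $n\le2$ this is the classical strictification theorem, so let $n=3$. We build a positive computad $\Gamma$ and a map $NF\Gamma\to U\cC$ in three steps, using Lemma \ref{free}. Take a vertex for each component of the space of objects, and send it to a point of that component. For each ordered pair of vertices, take an edge for each component of the space of $1$-cells between their images. For each ordered pair of parallel nonempty paths, take a face for each component of the space of $2$-cells between their images.

Lemma \ref{top} extends $F\Gamma$ to a strict $3$-category $W$ with a map $NW\to\cC$. Let $X$ have the same objects, and let $X(x,y)$ be the full sub-$2$-category of $W(x,y)$ on the nonempty paths. It is closed under composition and whiskering, and it is a model by construction.
\end{proof}

\begin{prop}\label{four}
Every weak $4$-category $\cC$ has a semistrict model.
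\end{prop}
\begin{proof}
Put $\cD^k=\cC_{\bullet,\bullet,k,0}$, so that $\cD^\bullet$ is a simplicial object of $\Ctwo$. Construct $NF\Gamma\to\cD^0$ as in the previous proof. For every ordered pair of parallel pure $2$-cells of $F\Gamma$, take one rule for each component of the space of $3$-cells between their images. This is a pure rewriting system. Let $\Gamma_\bullet$ and $Z$ be as in Definition \ref{system}, and write $Z(f,g)$ for the part of $Z$ with source path $f$ and target path $g$.

For a set $S$, let $C[S]$ be the free $2$-category on two parallel edges and an $S$-indexed family of faces from the first to the second. Consider the square of simplicial objects of $\Ctwo$
\[\begin{tikzcd}
\coprod_r NC[\partial\Delta^1_\bullet]\ar[r]\ar[d]& NF\Gamma\ar[d]\\
\coprod_r NC[\Delta^1_\bullet]\ar[r]& NF\Gamma_\bullet ,
\end{tikzcd}\]
whose top map picks out $r^0$ and $r^1$. By Lemma \ref{free}, in each degree both vertical maps freely attach the same $2$-cells, so the square is a pushout. An extension of the map $NC[\partial\Delta^1_\bullet]\to\cD^\bullet$ indexed by $r$ to $NC[\Delta^1_\bullet]$ is precisely a $3$-cell of $\cC$ between the images of $r^0$ and $r^1$. Choosing one in the component named by $r$, we obtain a map $NF\Gamma_\bullet\to U\cC$ of presheaves on $\Delta^3$.

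The functor $\ho$ preserves finite products. So there is a strict $3$-category $V$ with underlying $2$-category $F\Gamma$ whose category of $2$-cells and $3$-cells from $f$ to $g$ is $\ho Z(f,g)$. When the first two indices are fixed, the map $NF\Gamma_\bullet\to NV$ is a coproduct of finite products of the maps $Z(f,g)\to N\ho Z(f,g)$. It is therefore a categorical equivalence, by Propositions \ref{npc} and \ref{flag}. Complete Segal spaces are local with respect to categorical equivalences \cite{JT}, and each $\cC_{p,q,\bullet,0}$ is complete. Hence our map extends to $NV\to U\cC$.

Apply Lemma \ref{top} to obtain a strict $4$-category $W$ and a map $NW\to\cC$. Let $X\subset W$ consist of all objects, the nonempty paths, the pure $2$-cells, and all $3$-cells and $4$-cells between these. This is a $4$-semicategory. The vertices, edges, faces and rules provide the required surjectivity in dimensions $0$ to $3$, and Lemma \ref{top} provides the bijectivity in dimension $4$.
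\end{proof}

We turn to the obstruction. Apply the $3$-truncation functor $\operatorname{cosk}_4\operatorname{Sing}$ to $S^2\vee S^2$ and to its two spheres. This gives a $3$-type $K$ with subspaces $K_1,K_2$ meeting in the base point. The inclusion $K_1\vee K_2\to K$ is an isomorphism on $\pi_i$ for $i\le3$, and $\pi_4K=0$. So the inclusion is $4$-connected and, with integer coefficients,
\begin{equation}\label{vanish}
H^i(K,K_1\vee K_2)=0\qquad(i\le4).
\end{equation}

For a semicategory $M$ of dimension at least $2$, let $|M|$ be the geometric realization of the bisemisimplicial set $(NM)_{\bullet,\bullet,0,\dots,0}$. A map from $NM$ to the constant presheaf on a space $Y$ induces a map $|M|\to Y$. Each $2$-cell $c$ gives a square $[c]$ in $|M|$, and $[c']-[c]$ is a cycle when $c'$ is parallel to $c$.

\begin{rmk}\label{classes}
We shall use two properties of these cycles.
\begin{enumerate}
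\item Composing $c$ and $c'$ with the same $2$-cell $d$, horizontally or vertically, does not change the class of $[c']-[c]$. Indeed, the composable pairs $(d,c')$ and $(d,c)$ are $3$-dimensional cells of $|M|$, and the boundary of their difference is, up to sign, the difference of the two cycles.
\item If $M$ is a semistrict model of the constant presheaf on $K_i$, then for each $c$ there is a parallel $c'$ such that $[c']-[c]$ has nonzero image in $H_2(K_i)$. Indeed, the $2$-cells of $K_i$ with the boundary of $c$ are the fillers of the boundary of the square $[c]$. Every homotopy class of fillers is attained, and $\pi_2K_i=H_2(K_i)=\mathbb Z$.
\end{enumerate}
\end{rmk}

The next lemma slides cells inside a padded array. This device is due to Kock \cite{KockNote}, who used it to prove a commutativity law in double semigroups.

\begin{lemma}\label{cube}
Let $i\colon P_0\to P$ and $j\colon Q_0\to Q$ be morphisms of $m$-semicategories, $m\ge2$, and suppose that the left square below commutes strictly.
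\[\begin{tikzcd}
P_0\times Q_0\ar[r,"i\times1"]\ar[d,"1\times j"']&P\times Q_0\ar[d,"\lambda"]&& {*}\ar[r]\ar[d]&K_1\ar[d]\\
P_0\times Q\ar[r,"\mu"']&H&&K_2\ar[r]&K
\end{tikzcd}\]
Suppose given a map from its realization to the right square. Let $u\colon e\Rightarrow e$ in $P_0$ and $v\colon e'\Rightarrow e'$ in $Q_0$ be $2$-cells, where $e$ and $e'$ are endomorphisms of objects. Let $A$ be parallel to $iu$ and let $B$ be parallel to $jv$. Then at least one of the images
\[
[(A,v)]-[(iu,v)]\in H_2(K_1),\qquad [(u,B)]-[(u,jv)]\in H_2(K_2)
\]
is zero.
\end{lemma}
\begin{proof}
For nonempty intervals $I,J\subseteq\{1,2,3,4\}$, let $u(I,J)$ be the composite of the array of copies of $u$ with columns indexed by $I$ and rows by $J$. Let $A(I,J)$ be the composite of the array with $A$ in position $(3,3)$, if that position is present, and $iu$ elsewhere. Define $v(I,J)$ and $B(I,J)$ in the same way.

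Let $T$ be the semisimplicial square with two triangles
\[\begin{tikzcd}
(0,0)\ar[r]\ar[d]\ar[dr,"\delta"]&(3,2)\ar[d]\\
(2,3)\ar[r]&(4,4).
\end{tikzcd}\]
An edge $s\colon(a,b)\to(a',b')$ determines the nonempty intervals $s_1=\{a+1,\dots,a'\}$ and $s_2=\{b+1,\dots,b'\}$. For the horizontal edges $3$ lies in $s_1$ only, for the vertical edges it lies in $s_2$ only, and for $\delta$ it lies in both. For edges $s,t$ put
\[
h(s,t)=\begin{cases}
\lambda\big(A(s_1,t_1),v(s_2,t_2)\big)&\text{if }(3,3)\notin s_2\times t_2,\\
\mu\big(u(s_1,t_1),B(s_2,t_2)\big)&\text{if }(3,3)\notin s_1\times t_1.
\end{cases}
\]
The two formulas agree when both apply, and only $h(\delta,\delta)$ is left undefined. Each $h(s,t)$ is an endomorphism of the $1$-cell $\lambda\big((ie)^{|s_1|},(e')^{|s_2|}\big)$.

Let $(s',s'')$ and $(t',t'')$ be the pairs of short edges of two triangles of $T$, possibly the same. For $s,t\ne\delta$ we have
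\[
h(s',t)*_0h(s'',t)=h(\delta,t),\qquad h(s,t')*_1h(s,t'')=h(s,\delta),
\]
because in each equation a single formula applies to all three terms. Interchange then gives
\[
h(s',\delta)*_0h(s'',\delta)=h(\delta,t')*_1h(\delta,t'').
\]
The left side depends only on the first triangle and the right side only on the second. So all four composites are equal, and we define $h(\delta,\delta)$ to be their common value. We have constructed a map from the external product $T\boxtimes T$ to $(NH)_{\bullet,\bullet,0,\dots,0}$.

The realization of $T\boxtimes T$ is a $4$-cube. Write it as $E_1\times E_2$, where $E_1$ is the square of the two horizontal coordinates and $E_2$ is that of the two vertical ones. On $D_1=E_1\times\partial E_2$ the first formula lifts our map to $|P\times Q_0|$. On $D_2=\partial E_1\times E_2$ the second lifts it to $|P_0\times Q|$. On $D_1\cap D_2$ both lifts come from the map to $|P_0\times Q_0|$ given by the arrays of $u$ and $v$. We thus obtain a map from the square of inclusions formed by $D_1\cap D_2$, $D_1$, $D_2$ and $E_1\times E_2$ to the right square of the statement. The square of inclusions is cofibrant, so this map is represented by a continuous map
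\[
g\colon E_1\times E_2\to K,\qquad g(D_1)\subseteq K_1,\quad g(D_2)\subseteq K_2.
\]

Let $s$ be the top edge of $T$. The cell $(s,s)$ is a copy of $E_1$ lying over a corner of $E_2$, and it lifts to the $2$-cell $c=(A(s_1,s_1),v(s_2,s_2))$. Its boundary is filled in $|P_0\times Q_0|$ by $c_0=(u(s_1,s_1),v(s_2,s_2))$. So the class $d_1\in H_2(K_1)$ of $g$ on this copy of $(E_1,\partial E_1)$ is the image of $[c]-[(i\times1)c_0]$. Since $s_1=\{1,2,3\}$ and $s_2=\{1,2\}$, the cell $c$ is the composite of a $2\times2$ array with $(A,v)$ in the last corner. Replacing that corner by $(iu,v)$ gives $(i\times1)c_0$. By Remark \ref{classes}(1), $d_1$ is the first class in the statement. In the same way the second is the class $d_2$ of $g$ on a copy of $(E_2,\partial E_2)$.

By \eqref{vanish}, generators of $H^2(K_1)$ and $H^2(K_2)$ extend to classes $a\in H^2(K,K_2)$ and $b\in H^2(K,K_1)$, and $a\smile b=0$. On the other hand $g^*a\smile g^*b$ is $\pm d_1d_2$ times the generator of $H^4(E_1\times E_2,D_1\cup D_2)=\mathbb Z$. Hence $d_1d_2=0$.
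\end{proof}

It remains to find weak categories whose models would have to contain such a square. Note that a model of a point always has cells $e$ and $u$ as in the lemma, by surjectivity in dimensions $0$, $1$ and $2$.

\begin{prop}\label{nowhisker}
For $n\ge4$ there is a weak $n$-category with no semistrict model with whiskering.
\end{prop}
\begin{proof}
Consider the category enriched in Kan complexes with objects $0,1,2,3$ and
\[
\cC(0,2)=K_1,\qquad\cC(1,3)=K_2,\qquad\cC(0,3)=K.
\]
The other $\cC(a,b)$ are points for $a\le b$ and empty for $a>b$, and composition is given by the inclusions. Its nerve, taken constant in the other $n-1$ variables, is complete because the only equivalences are the identities. It is a weak $n$-category because the homs are $3$-types.

Suppose that $X\subset W$ is a model with whiskering. Choose objects of $X$ over $0,1,2,3$, denoted in the same way, and a $1$-cell $w\colon1\to2$. Put
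\[
P_0=X(0,1),\quad P=X(0,2),\quad Q_0=X(2,3),\quad Q=X(1,3),\quad H=X(0,3).
\]
Let $i$ and $j$ be whiskering by $w$, and let $\lambda$ and $\mu$ be composition. By inserting $w$, the resulting square maps to the square of face maps of $NW$ on the lists of objects $(0,1,2,3)$, $(0,2,3)$, $(0,1,3)$ and $(0,3)$. The latter is sent by $\Phi$ to the square formed by $*$, $K_1$, $K_2$ and $K$. The map $|P\times Q_0|\to K_1$ is homotopic to the projection to $|P|$ followed by the map induced by $\Phi_{0,2}$, and similarly for $K_2$. By Remark \ref{classes}(2) we can choose $A$ and $B$ making both classes in Lemma \ref{cube} nonzero, which is a contradiction.
\end{proof}

Without whiskering, the same square can be produced one dimension higher by the interchange law.

\begin{prop}\label{five}
For $n\ge5$ there is a weak $n$-category with no semistrict model.
\end{prop}
\begin{proof}
We abbreviate an element $(a,b)$ of the poset $[4]\times[4]$ to $ab$. Define a category $\cH$ enriched in Kan complexes with these elements as objects. The space $\cH(p,q)$ is empty unless $p\le q$. For $p\le q$ consider the conditions
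\[
\text{(i)}\ \ p\le12\ \text{ and }\ 23\le q,\qquad\qquad\text{(ii)}\ \ p\le21\ \text{ and }\ 32\le q.
\]
Let $\cH(p,q)$ be $K$ if both hold, $K_1$ if only (i) holds, $K_2$ if only (ii) holds, and the base point otherwise. Either condition forces $q\ge22$ and $p\not\ge22$. So in a composable string at most one hom space is not a point, and the inclusions define an associative composition.

Now form the $2$-category enriched in Kan complexes with objects $x,y,z$ and
\[
\cC(x,y)=[4],\qquad\cC(y,z)=[4],\qquad\cC(x,z)=\cH.
\]
The endomorphism categories are trivial and the remaining homs are empty. The composition $[4]\times[4]\to\cH$ is the identity on objects and picks out base points. The double nerve of $\cC$, taken constant in the other $n-2$ variables, is complete because the only invertible $1$-cells and $2$-cells are identities. It is a weak $n$-category because its spaces of $2$-cells are $3$-types.

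Suppose that $\Phi\colon NX\to\cC$ is a model. Choose objects over $x,y,z$, denoted in the same way, and $1$-cells $f_0,\dots,f_4\colon x\to y$ and $g_0,\dots,g_4\colon y\to z$ over the elements of $[4]$. For $1\le a\le4$, the $(n-2)$-semicategories
\[
L_a=X(x,y)(f_{a-1},f_a),\qquad R_a=X(y,z)(g_{a-1},g_a)
\]
are models of a point. Likewise $H(ab,cd)=X(x,z)(f_a*_0g_b,\,f_c*_0g_d)$ is a model of $\cH(ab,cd)$. For a longer list of indices let $H(p_0,\dots,p_k)$ denote $\prod_l H(p_{l-1},p_l)$. Consider the square
\begin{equation}\label{cross}
\begin{tikzcd}
\prod_aL_a\times\prod_aR_a\ar[r]\ar[d]&H(00,12,23,44)\ar[d]\\
H(00,21,32,44)\ar[r]&H(00,44).
\end{tikzcd}
\end{equation}
The maps into $H(00,44)$ are given by $*_1$. The top and left maps send $(l_1,\dots,l_4,r_1,\dots,r_4)$ respectively to
\begin{gather*}
\big(l_1*_0(r_1*_1r_2),\ \ l_2*_0r_3,\ \ (l_3*_1l_4)*_0r_4\big),\\
\big((l_1*_1l_2)*_0r_1,\ \ l_3*_0r_2,\ \ l_4*_0(r_3*_1r_4)\big).
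\end{gather*}
The square commutes by interchange.

On nerves, \eqref{cross} and its commutativity are built from face maps and the semisimplicial map $NX(x,y)\times NX(y,z)\to NX(x,z)$. This last map is the inverse of a Segal map followed by a face map. The construction is therefore natural with respect to $\Phi$. Applied to $\cC$, it gives the square formed by $*$, $K_1$, $K_2$ and $K$, so the realization of \eqref{cross} maps to that square.

Finally put $O=L_1\times L_4\times R_1\times R_4$ and $H=H(00,44)$, and let
\begin{align*}
P_0&=O\times L_2\times R_3,& P&=O\times H(12,23),\\
Q_0&=L_3\times R_2,& Q&=H(21,32),
\end{align*}
with $i$ and $j$ given by $*_0$. The formulas above factor the top map of \eqref{cross} through $P\times Q_0$ and the left map through $P_0\times Q$. This gives a square as in Lemma \ref{cube}, with a strict map to \eqref{cross}. The resulting map $|P\times Q_0|\to K_1$ is homotopic to the projection to $|H(12,23)|$ followed by the map induced by $\Phi$, and similarly for $K_2$. Choose $A$ to agree with $iu$ in the factor $O$, and choose its other component and $B$ by Remark \ref{classes}(2). Both classes in Lemma \ref{cube} are then nonzero, which is a contradiction.
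\end{proof}

We can now assemble the main theorem.

\begin{thrm}\label{main}
Every weak $n$-category has a semistrict model if and only if $n\le4$. Every weak $n$-category has a semistrict model with whiskering if and only if $n\le3$.
\end{thrm}
\begin{proof}
Propositions \ref{three} and \ref{four} give models for $n\le4$, and Proposition \ref{five} gives a counterexample for each $n\ge5$. The models of Proposition \ref{three} have whiskering, and Proposition \ref{nowhisker} shows that this cannot always be achieved for $n\ge4$.
\end{proof}

\begin{rmk}
The cells $A$ and $B$ in the proof of Proposition \ref{five} are attached along horizontal composites, which are not round. There is therefore no conflict with \cite{Henry,CH}, and the theorem shows that some restriction on the strict operations is unavoidable for $n$-categories. In an $n$-groupoid every nonempty hom space is equivalent to a loop space, so its Whitehead products vanish and $K$ cannot occur as a hom. A counterexample to the conjecture for groupoids would need a different obstruction.
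\end{rmk}

\end{document}
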